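\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\pair}[1]{\langle#1\rangle}
\newcommand{\ov}[1]{\overline{#1}}
\def\qq{\mathbb{Q}}
\def\rr{\mathbb{R}}
\def\zz{\mathbb{Z}}
\def\cc{\mathbb{C}}
\def\BB{\mathbb{B}}
\def\YY{\mathcal{Y}}
\def\CC{\mathcal{C}}
\def\Gr{\mathrm{Gr}}
\def\hgt{\mathrm{ht}}
\def\vol{\mathrm{vol}}
\def\eps{\varepsilon}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Variation of the Beilinson--Bloch height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Beilinson--Bloch height pairing of two homologically trivial cycles moving in a family over a number field. We show that, at infinity and at all but finitely many primes, the local pairings are the Green functions of an adelic divisor. For cycles of any codimension on an abelian scheme, and more generally in families of abelian type, this holds at every prime. For such families we deduce that the height of a non-degenerate primitive cycle dominates an ample Weil height on a dense open set, and we extend the specialization theorems of Tate and Silverman to Chow groups. For arbitrary families the same consequences hold in bounded degree under the weight--monodromy conjecture. Unconditionally, in a non-constant family over projective space the height can violate Beilinson's Hodge index conjecture only on a set of rational points of density zero.
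\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a smooth, geometrically connected, quasi-projective variety over a number field $k\subset\cc$, and let $f\colon X\to S$ be a smooth projective morphism with geometrically connected fibers of dimension $d$. Let $Z$ and $Z'$ be cycle classes on $X$, of codimensions $q$ and $d+1-q$, that are homologically trivial on the fibers. In this paper we determine how the height pairing $\pair{Z_s,Z'_s}$ of A.~Beilinson \cite{be} and S.~Bloch \cite{bl} varies with $s\in S(\ov\qq)$. We deduce that for most $s$ it has the sign predicted by Beilinson.

To state the result we recall the shape of the pairing; details are in Section~\ref{sec:prelim}. After moving $Z$ and shrinking $S$, both classes are represented by cycles that are flat over $S$ and have disjoint supports. The height is then a sum of local pairings $\pair{Z_s,Z'_s}_p$, where $p$ is a prime or $\infty$. At $\infty$ the local pairing is the height of a biextension of Hodge structures. At a prime it is given by Beilinson's $\ell$-adic index. This index is defined if the weight--monodromy conjecture holds for $X_s$, and is conjectured to be rational and independent of $\ell$. In order not to assume rationality we embed $\qq_\ell$ in $\cc$ and take real parts. This has no effect when Beilinson's intersection-theoretic definition applies, as it does for abelian varieties.

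We say that $f$ is \emph{of abelian type} if, after a dominant \'etale base change, there is an abelian scheme with first cohomology $H$ such that $R^{2q-1}f_*\qq_\ell(q)$ is a direct summand of a finite sum of sheaves $H^{\otimes(2j-1)}(j)$. Abelian schemes and fiber products of families of curves and abelian varieties are of abelian type for every $q$. We write (WM) for the weight--monodromy conjecture for smooth projective varieties over $p$-adic fields. We fix an ample Weil height $h\geq 1$ on a projective compactification of $S$.

Our main result is phrased in terms of the adelic divisors of X.~Yuan and S.~Zhang \cite{yz}.

\begin{theorem}\label{main}
There are a dense open subset $U\subset S$, a finite set $\Sigma$ of primes, and an adelic divisor $\ov D$ on $U$, with trivial underlying divisor and Green functions $g_p$, with the following properties.
\begin{enumerate}
\item Let $p=\infty$ or let $p$ be a prime outside $\Sigma$. For all $s\in U(\ov\qq_p)$ the pairing $\pair{Z_s,Z'_s}_p$ is defined and equals $g_p(s)$. For finite $p$, Beilinson's index is rational and independent of $\ell\neq p$.
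\item If $f$ is of abelian type, then $\pair{Z_s,Z'_s}_p$ is defined and equals $g_p(s)$ for all $p$. Hence $\pair{Z_s,Z'_s}=h_{\ov D}(s)$ for all $s\in U(\ov\qq)$.
\item Assume \textup{(WM)}. For all $\eps>0$ and $\delta\geq1$ there is a constant $C$ such that
\[ |\pair{Z_s,Z'_s}-h_{\ov D}(s)|\leq \eps\, h(s)+C \]
for all $s\in U(\ov\qq)$ of degree at most $\delta$.
\end{enumerate}
\end{theorem}

The motivation comes from Beilinson's Hodge index conjecture. Let $\eta$ be a relatively ample class and suppose that $2q\leq d+1$. Call $Z$ \emph{primitive} if $\eta^{d+2-2q}Z$ vanishes in the rational Chow group of the generic fiber. For such $Z$ we take $Z'=\eta^{d+1-2q}Z$ and put
\[ \hat h(Z_s)=(-1)^q\pair{Z_s,Z'_s},\qquad \beta_Z=(-1)^q\,\frac{i}{\pi}\partial\bar\partial\,\pair{Z_s,Z'_s}_\infty . \]
The conjecture predicts that $\hat h(Z_s)>0$ unless $Z_s$ is torsion. Its archimedean counterpart is known.

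\begin{theorem}[{R.~Hain \cite{ha1}, \cite[Theorem~13.1]{ha2}; see also \cite[Section~2]{gz1}}]\label{hain}
The Betti form $\beta_Z$ is semipositive. It vanishes on a tangent vector if and only if the normal function of $Z$, viewed as a section of a flat bundle of real tori, has zero derivative in that direction.
\end{theorem}

Combining Theorems \ref{main} and \ref{hain} gives positivity and a Northcott property.

\begin{theorem}\label{positivity}
Let $Z$ be primitive and assume that $\beta_Z^{\dim S}$ is not identically zero. If $f$ is of abelian type, there are a dense open subset $U\subset S$ and constants $\eps>0$ and $C$ such that
\[ \hat h(Z_s)\geq \eps\, h(s)-C\qquad\text{for all } s\in U(\ov\qq). \]
For arbitrary $f$ the same holds under \textup{(WM)}, with $C$ depending on the degree of $s$. In both cases $U$ has only finitely many points of bounded degree at which $\hat h(Z_s)$ lies below a given bound.
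\end{theorem}

Let $\ov S$ be a smooth compactification of $S$. Near a general point of a boundary component with local equation $z$, the quotient $\pair{Z_s,Z'_s}_\infty/(-\log|z|)$ has a rational limit \cite{pe}. The $\qq$-divisor with these coefficients is the \emph{Lear extension} of \cite{ha2,bhj}. We denote it by $D(Z,Z')$. Over a curve it governs the height completely.

\begin{theorem}\label{curves}
Let $S$ be a curve and let $f$ be of abelian type.
\begin{enumerate}
\item Outside a finite subset of $S(\ov\qq)$ we have $\pair{Z_s,Z'_s}=h_{D(Z,Z')}(s)+O(1)$.
\item Let $\Lambda$ be a finite-dimensional $\qq$-vector space of primitive classes, no non-zero element of which has a locally constant normal function. For all $s$ outside a set of bounded height, the form $Z\mapsto\hat h(Z_s)$ is positive definite on $\Lambda$. In particular $\Lambda$ injects into $\mathrm{CH}^q(X_s)_\qq$.
\end{enumerate}
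For arbitrary $f$, both statements hold under \textup{(WM)} for points of bounded degree.
\end{theorem}

The last consequence needs no conjecture and no hypothesis on the fibers. Rational points of $\mathbb{P}^n$ are ordered by the standard height $h$.

\begin{theorem}\label{density}
Let $S$ be open in $\mathbb{P}^n_\qq$ and put $c=\deg D(Z,Z')$. For each $\eps>0$, the set of $s\in S(\qq)$ for which $\pair{Z_s,Z'_s}$ is defined and differs from $c\,h(s)$ by more than $\eps\,h(s)$ has density zero. If $Z$ is primitive, $Z'=\eta^{d+1-2q}Z$, and the normal function of $Z$ is not locally constant, then $(-1)^qc>0$.
\end{theorem}

For example, the difference of two fixed skew lines on a quintic threefold has height asymptotic to $14\,h(s)$, for a set of quintics of density one.

For divisors and zero-cycles the pairing is that of N\'eron and Tate. There Theorem~\ref{curves} is due to J.~Tate \cite{ta} and J.~Silverman \cite{si} for elliptic surfaces, with part (2) proved in \cite{si} for all abelian schemes. The adelic divisor was constructed in \cite{yz}, and Theorem~\ref{positivity} is the height inequality of V.~Dimitrov, Z.~Gao and P.~Habegger \cite{dgh}.

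In higher codimension, the adelic line bundle for the Gross--Schoen and Ceresa cycles was constructed by Yuan \cite{yu} and by Gao and Zhang \cite{gz1}, and Theorem~\ref{positivity} for these cycles is the main result of \cite{gz1}. K.~Gu \cite{gu} treats generalized Ceresa cycles. These constructions express the height through Deligne pairings. Gao and Zhang propose in \cite{gz1} to extend their results to general families. They carry out the geometric half of this program in \cite{gz2}, where they note that the arithmetic half is available only for the Gross--Schoen and Ceresa cycles. The variation of heights of motives in families is also discussed by K.~Kato \cite{ka2}.

We use monodromy in place of Deligne pairings. The archimedean height grows along test curves at a rate $\mu(x)$ which depends on the orders of contact $x$ with the boundary. The failure of $\mu$ to be linear is the height jump, studied by Hain \cite{ha2}, by P.~Brosnan and G.~Pearlstein \cite{bp}, and by J.~I.~Burgos Gil, D.~Holmes and R.~de Jong \cite{bhj}. We show that the same function $\mu$ computes the local pairing at almost all primes, and that it has a continuous analogue at the remaining primes when $f$ is of abelian type. For the comparison between archimedean growth and the $\ell$-adic index over a complex disk, see Y.~Nakayama \cite{na}.

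Our rescaling argument is borrowed from the proofs of the $\mathrm{SL}_2$-orbit theorems \cite{cks,knu,hp}. Its formulation in pure linear algebra goes back to P.~Deligne, and its use for non-archimedean heights was proposed by Kato \cite{ka1}.

Two limitations should be noted. For families not of abelian type, we have no unconditional control near the boundary at the primes in $\Sigma$, where the pairing is not known to exist. We also do not prove that $\ov D$ extends across $S\setminus U$, or that it is integrable.

Section~\ref{sec:prelim} contains the definitions and the key Lemma~\ref{rescale}. Theorem~\ref{main} is proved in Section~\ref{sec:main}, and Theorems \ref{positivity}--\ref{density} in Section~\ref{sec:applications}.

\section{Preliminary results}\label{sec:prelim}

\subsection{Biextensions and local heights}

A \emph{biextension space} is a finite-dimensional vector space $B$ over a field of characteristic zero, with a filtration $W_{-2}\subset W_{-1}\subset W_0=B$, a basis vector $e'$ of the line $W_{-2}$, and an identification of $B/W_{-1}$ with the ground field. We put $V=W_{-1}/W_{-2}$. A \emph{lift} is a vector mapping to $1\in B/W_{-1}$. All endomorphisms of $B$ are assumed to preserve $W$.

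\begin{definition}
Let $N$ be a nilpotent endomorphism of $B$. We say that $\mu(N)$ is \emph{defined} if $e'\notin N(W_{-1})$ and some lift $e$ satisfies $Ne\in W_{-2}$. We then put $Ne=\mu(N)e'$. The first condition makes $\mu(N)$ independent of $e$.
\end{definition}

Suppose that $B$ is real and that a filtration $F$ makes $(B,W,F)$ a mixed Hodge structure. Since $V_\cc=V\oplus F^0V_\cc$, there are a real lift $e$, unique modulo $W_{-2}$, and a number $\tau\in\cc$ with $e+\tau e'\in F^0$. We put $\hgt(F)=2\pi\,\mathrm{Im}\,\tau$. This depends continuously on $F$. If an automorphism $\gamma$ of $B$ acts trivially on $B/W_{-1}$ and by the scalar $c$ on $W_{-2}$, then
\begin{equation}\label{scaling}
\mu(\gamma N\gamma^{-1})=c\,\mu(N),\qquad \hgt(\gamma F)=c\,\hgt(F).
\end{equation}

Let $Z_0,Z_0'$ be homologically trivial cycles of codimensions $q$ and $d+1-q$, with disjoint supports, on a smooth projective variety $X_0$ of dimension $d$ over a field $K$. In Betti or $\ell$-adic cohomology, the cycle classes single out a subquotient $B$ of $H^{2q-1}(X_0\setminus|Z_0|,|Z_0'|)(q)$. It is a biextension space with graded pieces $\qq(1)$, $H^{2q-1}(X_0)(q)$ and $\qq(0)$. The local pairings of \cite{be} are described in terms of $B$ as follows; see \cite{ha1,sc}.

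If $K=\cc$, then $\pair{Z_0,Z_0'}_\infty=\hgt(F)$.

Let $K$ be a finite extension of $\qq_p$ with uniformizer $\varpi$, and let $\ell\ne p$. Let $N$ be the logarithm of the unipotent part of inertia on $B$, where the same generator of $\zz_\ell(1)$ is used to define $N$ and $e'$. Beilinson's \emph{index} is $\mu(N)\in\qq_\ell$, when this is defined. Suppose it is defined, and that $Z_0$ extends to a $\qq$-cycle on a regular proper model with trivial class on the geometric special fiber. Then the index is the intersection multiplicity of that extension with any extension of $Z_0'$. The same holds over $\cc((t))$.

We fix two \emph{auxiliary primes} $\ell$ and embeddings $\iota\colon\qq_\ell\to\cc$, and assign to each $p$ an auxiliary prime $\ell\neq p$. With $|p|=1/p$ we put
\[ \pair{Z_0,Z_0'}_p=-\mathrm{Re}\,\iota(\mu(N))\cdot\log|\varpi| . \]
This is unchanged by finite extensions of $K$. Signs are normalized so that the Kummer extension attached to $a\in K^\times$ has height $-\log|a|$ at every place.

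We write $\ov\qq_\infty=\cc$. Over a number field $K$ the global pairing is
\[ \pair{Z_0,Z_0'}=\frac{1}{[K:\qq]}\sum_{p\leq\infty}\ \sum_{\sigma\colon K\to\ov\qq_p}\pair{\sigma Z_0,\sigma Z_0'}_p . \]
It is bilinear and depends only on the rational equivalence classes \cite{be}.

\begin{remark}
For an abelian variety this is the pairing of K.~K\"unnemann \cite{ku}, so that $\ell$ and $\iota$ play no role. Indeed, take one of his strictly semistable models. Each closed stratum $T$ of the special fiber is a toric bundle over the abelian part $A_0$ of the reduction, attached to algebraically trivial line bundles. So $H^*(T)=H^*(A_0)\otimes R_T$, where $R_T$ is a $\qq$-algebra generated by boundary divisors. Restriction and Gysin maps act on the second factor only.

As the index is defined, a weight argument gives $\ell$-adic classes on the components whose Gysin images cancel the closure of $Z_0$ on every component. Applying a $\qq$-linear projection of $H^*(A_0)$ onto its algebraic classes makes them algebraic. The corrected cycle has a Frobenius invariant class that dies on all components. By weights it vanishes on the special fiber, so the index is an intersection multiplicity.
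\end{remark}

\subsection{Adelic divisors}

We regard varieties over number fields as schemes over $\qq$. Let $U$ be a smooth variety and $\mathcal U$ a normal quasi-projective model of $U$ over $\zz$. A \emph{model divisor} $\ov D$ is a $\qq$-Cartier divisor $D$ on a normal projective compactification of $\mathcal U$, supported outside $\mathcal U$, with a continuous conjugation invariant Green function $g_{D,\infty}$. For a prime $p$ and $s\in U(\ov\qq_p)$ we put $g_{D,p}(s)=-\log|z(s)|$, where $z$ is an equation of $D$ at the reduction of $s$. A \emph{boundary divisor} is an effective model divisor $\ov E$ whose support is the whole complement of $\mathcal U$ and with $g_{E,\infty}>0$. Every model divisor is bounded by a multiple of $\ov E$.

\begin{definition}\label{def:adelic}
A family of functions $g_p\colon U(\ov\qq_p)\to\rr$, for $p\leq\infty$, is \emph{adelic} if there are $\mathcal U$ and $\ov E$ as above such that for each $\eps>0$ some model divisor $\ov D_\eps$ satisfies
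\begin{equation}\label{approx}
|g_p-g_{D_\eps,p}|\leq\eps\, g_{E,p}\qquad\text{for all } p\leq\infty .
\end{equation}
\end{definition}

The $\ov D_\eps$ are then Cauchy for the boundary topology of \cite{yz}. Their limit is an adelic divisor $\ov D$ with trivial underlying divisor and Green functions $g_p$. Its height at $s\in U(K)$ is $h_{\ov D}(s)=[K:\qq]^{-1}\sum_{p,\sigma}g_p(\sigma s)$.

\begin{lemma}\label{norm}
Let $\pi\colon U'\to U$ be dominant and generically finite, and let $(g_p')$ be adelic on $U'$. The averages of the $g'_p$ over the fibers of $\pi$ form an adelic family on a dense open subset of $U$.
\end{lemma}
\begin{proof}
Shrink the models so that $\pi\colon\mathcal U'\to\mathcal U$ is finite \'etale. By Raynaud--Gruson flattening, each compactification of $\mathcal U'$ is dominated by one that is finite and flat over a normal compactification of $\mathcal U$. The norm of a model divisor is thus a model divisor, and its Green functions are the sums over the fibers. Take norms in \eqref{approx}.
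\end{proof}

\subsection{Rescaling of monodromy cones}

Let $B$ be a real or complex biextension space with commuting nilpotent endomorphisms $N_1,\dots,N_r$. We write $N(x)=\sum x_iN_i$ and $|x|=\sum|x_i|$.

For $J\subset\{1,\dots,r\}$, a \emph{$J$-grading} is a $\zz$-grading of $B$, compatible with $W$, in which $B/W_{-1}$ has degree $0$, $W_{-2}$ has degree $-2$, and the $N_i$ with $i\in J$ have degree $-2$. We identify a grading with its degree operator. Its \emph{filtration} is $M_w=\bigoplus_{v\leq w}B_v$. An operator $T$ preserving two filtrations $M,M'$ \emph{links $M$ to $M'$} if, for every $w$, the filtration induced by $M'$ on $\Gr^M_wV$ is the monodromy filtration of $T$ centered at $w$.

Fix a grading with filtration $M$. An operator $T$ of degree $-2$ is \emph{Lefschetz} if it links $W$ to $M$, that is, if all maps $T^j\colon V_{j-1}\to V_{-j-1}$ are bijective. This is an open condition, and it has two consequences.
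\begin{itemize}
\item[(L1)] As $T\colon V_0\to V_{-2}$ is bijective, there is a unique lift $e$ of degree $0$ with $Te\in W_{-2}$, and $e'\notin T(W_{-1})$. So $\mu(T)$ is defined, and is a regular function on the set of Lefschetz operators.
\item[(L2)] The filtration $M$ is the monodromy filtration of $T$ relative to $W$, which is unique \cite[1.6.13]{de}. So $M$ is preserved by every automorphism that rescales $T$, and hence by every endomorphism that commutes with $T$.
\end{itemize}

Consider a sequence of points $x\in\rr_{>0}^r$; we omit the index of the sequence. We call it \emph{ordered} if there are
\begin{itemize}
\item sets $\emptyset=I_0\subsetneq I_1\subsetneq\dots\subsetneq I_m=\{1,\dots,r\}$,
\item positive sequences $t_1,\dots,t_m$ with $t_j/t_{j+1}\to\infty$ for $j<m$, and
\item vectors $\theta_j\in\rr_{>0}^{I_j\setminus I_{j-1}}$ with $x_i/t_j\to\theta_{j,i}$ for $i\in I_j\setminus I_{j-1}$.
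\end{itemize}
Every sequence has an ordered subsequence. We put $t_{m+1}=1$ and $T_j=N(\theta_j)$.

\begin{lemma}\label{rescale}
Let $x$ be an ordered sequence. Suppose given $I_j$-gradings with filtrations $M^j$ for $1\leq j\leq m$, put $M^0=W$, and assume that
\begin{itemize}
\item[(a)] $T_j$ links $M^{j-1}$ to $M^j$ for $1\leq j\leq m$;
\item[(b)] $\sum_{i\in I_j}N_i$ links $W$ to $M^j$ for $1\leq j<m$.
\end{itemize}
Then $\mu(N(x))$ is eventually defined, and $\mu(N(x))/t_1\to\mu(T_1)$.

More precisely, let $Y_m$ be the last grading. Let $G$ be a torus of automorphisms of $B$ that contains the cocharacter $Y_m$, acts trivially on $B/W_{-1}$, and multiplies all $N_i$ by one character. Then there are $I_j$-gradings $Y_j$ with filtrations $M^j$, commuting with each other and with $G$, such that for
\[ \gamma=\prod_{j=1}^m (t_j/t_{j+1})^{Y_j/2} \]
the operators $\gamma N(x)\gamma^{-1}$ converge to an operator $\widehat T$ that is Lefschetz for $Y_m$. Moreover, $\widehat Te=\mu(T_1)e'$ for some $G$-invariant lift $e$.
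\end{lemma}

\begin{proof}
We choose the $Y_j$ by descending induction. For $j<m$, the $I_j$-gradings with filtration $M^j$ form a non-empty affine subspace of $\mathrm{End}(B)$, defined by
\[ (Y-w)M^j_w\subset M^j_{w-1},\qquad [Y,N_i]=-2N_i\quad(i\in I_j). \]
The torus generated by $G$ and $Y_{j+1},\dots,Y_m$ multiplies the $N_i$ with $i\in I_j$ by one character. By (b) and (L2) it preserves $M^j$, so it acts on this affine space. We let $Y_j$ be a fixed point.

Let $i\in I_j\setminus I_{j-1}$. Then $N_i$ has degree $-2$ for $Y_j,\dots,Y_m$. By (L2) its components have degree at most $0$ for $Y_1,\dots,Y_{j-1}$. Hence $t_j\gamma N_i\gamma^{-1}$ converges to the component of $N_i$ of degree $0$ for $Y_1,\dots,Y_{j-1}$. Write $\widehat T_j$ for the same component of $T_j$. Then
\[ \gamma N(x)\gamma^{-1}\to\widehat T=\widehat T_1+\dots+\widehat T_m . \]
We have $\widehat T_1=T_1$, and the $\widehat T_j$ commute because they are limits of commuting operators.

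We now work on $V$, where we put $Y_0=-1$ and $H_j=Y_j-Y_{j-1}$. Let $T_j'$ be the component of $T_j$ of degree $0$ for $Y_{j-1}$. By (a), the pair $(T_j',H_j)$ extends to an action of $\mathfrak{sl}_2$ on $V$. For $i\in I_{j-1}$ the operator $N_i$ commutes with $T_j'$ and $H_j$, hence with this action. By (b) the action therefore preserves $M^1,\dots,M^{j-1}$. Taking components of degree $0$ for $Y_1,\dots,Y_{j-1}$, we see that $(\widehat T_j,H_j)$ also extends to an action of $\mathfrak{sl}_2$.

For $l\neq j$, the operators $\widehat T_l$ and $H_l$ commute with $\widehat T_j$ and $H_j$. So these $m$ actions commute. The diagonal action contains $\widehat T$ and $\sum H_j=Y_m+1$. Thus $\widehat T$ is Lefschetz for $Y_m$.

By (a), $T_1$ is Lefschetz for $Y_1$. Let $e$ be the lift given by (L1). Being unique, it is fixed by $G$. For $j\geq2$ the vector $\widehat T_je\in W_{-1}$ has degree $0$ for $Y_1$, and $T_1\widehat T_je=\widehat T_jT_1e=0$. Since $T_1$ is injective on the degree $0$ part of $W_{-1}$, we get $\widehat T_je=0$. Hence $\widehat Te=\mu(T_1)e'$.

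Finally $\gamma e'=t_1^{-1}e'$. So the first assertion follows from \eqref{scaling} and (L1), taking for $G$ the torus generated by $Y_m$.
\end{proof}

\begin{definition}
We call $(B,N_1,\dots,N_r)$ a \emph{Lefschetz system} if for every $J$ there is a $J$-grading with filtration $M^J$, where $M^\emptyset=W$, such that $N(\theta)$ links $M^J$ to $M^{J'}$ for all $J\subsetneq J'$ and all $\theta\in\rr_{>0}^{J'\setminus J}$.
\end{definition}

\begin{corollary}\label{continuous}
For a Lefschetz system, the function $x\mapsto\mu(N(x))$ is defined and continuous on the closed cone $\rr_{\geq0}^r$.
\end{corollary}
\begin{proof}
It is defined by (L1). Let a sequence converge to $x^0\neq0$. After passing to a subsequence and discarding coordinates that vanish along it, it is ordered with $t_1=1$ and $\theta_1=x^0$. Lemma~\ref{rescale} gives continuity at $x^0$. Continuity at $0$ follows by homogeneity.
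\end{proof}

\subsection{Admissible variations}

Let $\Delta$ be the unit disk. Let $\BB$ be an admissible graded-polarizable variation of biextensions on $(\Delta^*)^r\times\Delta^{n-r}$, with unipotent monodromy logarithms $N_1,\dots,N_r$. We use the following results of E.~Cattani and A.~Kaplan \cite{ck} and M.~Kashiwara \cite{kas}.

For each $J$, the monodromy filtration $M^J$ of $N(x)$ relative to $W$ exists and is independent of $x\in\rr_{>0}^J$. For $J\subsetneq J'$ and $\theta\in\rr_{>0}^{J'\setminus J}$, the operator $N(\theta)$ links $M^J$ to $M^{J'}$. The Hodge filtration extends to the canonical extension, with locally free $\Gr_F\Gr^W$. Its value $F_\infty$ at the origin and $M=M^{\{1,\dots,r\}}$ form a mixed Hodge structure. For this structure $W$ is a filtration by substructures and the $N_i$ are morphisms of type $(-1,-1)$.

By Deligne's splitting \cite[Proposition~2.20]{cks} we have $F_\infty=e^{i\delta}\widetilde F$, where $(\widetilde F,M)$ is split over $\rr$. The operator $\delta$ preserves $W$, commutes with the $N_i$, and satisfies $\delta M_w\subset M_{w-2}$. The splitting of $(\widetilde F,M)$ is a real $\{1,\dots,r\}$-grading. The same construction on the other boundary strata gives real $J$-gradings. So $(B,N_1,\dots,N_r)$ is a Lefschetz system.

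\begin{proposition}\label{arch}
Put $x_i=-\log|s_i|$ for $1\leq i\leq r$. Then
\[ \hgt(\BB_s)=\mu(N(x))+o(|x|)\qquad\text{as } s\to0 . \]
\end{proposition}
\begin{proof}
Write $s_j=e^{2\pi i z_j}$ for $j\leq r$. Let $\mathfrak g^{a,b}$ be Deligne's bigrading, for $(F_\infty,M)$, of the endomorphisms of $B_\cc$ preserving $W$. Near the origin the Hodge filtration has the form
\[ F(z)=e^{N(z)}e^{\Gamma(s)}F_\infty , \]
where $\Gamma$ is holomorphic with values in $\bigoplus_{a<0}\mathfrak g^{a,b}$ and $\Gamma(0)=0$.

On the divisor $s_j=0$, Griffiths transversality gives $e^{-\Gamma}N_je^{\Gamma}\in\bigoplus_{a\geq-1}\mathfrak g^{a,b}$. On the other hand $e^{-\Gamma}N_je^{\Gamma}-N_j$ lies in $\bigoplus_{a\leq-2}\mathfrak g^{a,b}$. So $\Gamma$ commutes with $N_j$ on that divisor.

It suffices to treat a sequence $s\to0$ for which $y=\mathrm{Im}\,z=x/2\pi$ is ordered. Note that $t_m\to\infty$. Apply Lemma~\ref{rescale} over $\rr$, with $G$ the Deligne torus of $(\widetilde F,M)$. Then $\gamma$ is real and fixes $\widetilde F$. By (L2) the operator $\delta$ preserves every $M^j$, and it lowers $M^m$. Hence $\gamma\delta\gamma^{-1}\to0$.

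Let $\Gamma_j$ be obtained from $\Gamma$ by setting $s_i=0$ for $i\in I_j$. The difference $\Gamma_{j-1}-\Gamma_j$ is $O(e^{-ct_j})$ for some $c>0$, and by (L2) it preserves $M^1,\dots,M^{j-1}$. So conjugation by $\gamma$ multiplies its norm by at most a power of $t_j$. The remaining term $\Gamma_m$ tends to $0$ and preserves every $M^j$. Hence $\gamma\Gamma\gamma^{-1}\to0$, and
\[ \gamma\, e^{-N(\mathrm{Re}\,z)}F(z)\longrightarrow e^{i\widehat T}\widetilde F . \]

The operator $\widehat T$ is real, Lefschetz, and of type $(-1,-1)$ for $(\widetilde F,M)$. Its Lefschetz decomposition writes $V$ as a sum of tensor products of pure Hodge structures with symmetric powers of the standard representation of $\mathfrak{sl}_2$. It follows that $e^{i\widehat T}\widetilde F$ is pure of weight $-1$ on $V$, so the limit is a mixed Hodge structure. Its $F^0$ contains $e^{i\widehat T}e=e+i\mu(T_1)e'$, so its height is $2\pi\mu(T_1)$.

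By \eqref{scaling} we obtain $\hgt(\BB_s)/t_1\to2\pi\mu(T_1)$. By Lemma~\ref{rescale}, $\mu(N(x))/t_1$ has the same limit.
\end{proof}

\section{Variation of the Beilinson--Bloch height}\label{sec:main}

We return to the family $f\colon X\to S$. Choose an embedded resolution of $|Z|\cup|Z'|$ in the generic fiber and spread it out. After shrinking $S$ we obtain a regular quasi-projective model $\mathcal S$ over $\zz$ with the following property. The biextensions of the fibers form an admissible variation $\BB$ on $S(\cc)$ and, for every $\ell$, a lisse sheaf $\BB_\ell$ on $\mathcal S[1/\ell]$. Artin's comparison theorem identifies $\BB_\ell$ with $\BB\otimes\qq_\ell$ on $S(\cc)$.

We apply A.~J.~de Jong's theorem \cite[Theorem~8.2]{dj}, inverting finitely many primes on $\mathcal S$ if necessary. It gives an integral regular scheme $\YY$, projective and flat over $\zz$, a strict normal crossings divisor $E=\sum_{i\in\Omega}E_i$ on $\YY$, and an alteration $\pi\colon\YY\setminus E\to\mathcal S$. We may arrange the following.
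\begin{itemize}
\item[(i)] For both auxiliary primes $\ell$, the sheaf $\pi^*\BB_\ell$ has a lattice that is constant modulo $\ell^2$.
\item[(ii)] If $f$ is of abelian type, the abelian variety and the direct summand in the definition exist over the function field of $\YY$, and the abelian variety extends to a semi-abelian scheme over $\YY$.
\item[(iii)] Each intersection $E_I=\bigcap_{i\in I}E_i$ is empty or irreducible.
\end{itemize}
Conditions (i) and (ii) are obtained by a preliminary alteration, using Gabber's lemma \cite{de2} for (ii). Condition (iii) is obtained by blowing up the strata in order of increasing dimension.

Let $S'$ be the generic fiber of $\YY\setminus E$. We pull everything back to $S'$. Put $E_I^\circ=E_I\setminus\bigcup_{i\notin I}E_i$. A non-empty $E_I$ is \emph{horizontal} if it dominates $\mathrm{Spec}\,\zz$, and \emph{vertical} otherwise. Let $\Sigma$ be the finite set of primes lying below a vertical stratum. Let
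\[ \CC^{\mathrm{hor}}\subset\CC\subset\rr_{\geq0}^\Omega \]
be the unions of the cones $\rr_{\geq0}^I$ with $E_I$ horizontal, respectively non-empty.

Give each $E_i$ a positive Green function. For $s\in S'(\ov\qq_p)$ put $x(s)=(g_{E_i,p}(s))_{i\in\Omega}$. Then $\ov E$ is a boundary divisor with $g_{E,p}(s)=|x(s)|$. For finite $p$ we have $x(s)\in\CC$, and $x(s)\in\CC^{\mathrm{hor}}$ if $p\notin\Sigma$.

\begin{lemma}\label{local}
Let $E_I$ be non-empty. Let $\ell$ be any prime if $E_I$ is horizontal, and the auxiliary prime assigned to $p$ if $E_I$ is vertical over $p$. There is a biextension space $B$ over $\qq_\ell$, with commuting nilpotent endomorphisms $(N_i)_{i\in I}$, such that the following holds.
\begin{enumerate}
\item Let $K$ be a finite extension of $\qq_p$, with $p\neq\ell$, and let $s\in S'(K)$ reduce into $E_I^\circ$. Then $\BB_{\ell,s}$ with its monodromy logarithm is isomorphic to $B$ with $\sum_i\mathrm{ord}_K(z_i(s))N_i$, where $z_i$ is a local equation of $E_i$.
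\item The system attached to $J\subset I$ is isomorphic to $(B,(N_i)_{i\in J})$.
\item If $E_I$ is horizontal, then $\BB$ has unipotent local monodromy at every complex point of $E_I^\circ$, and $(B,(N_i))$ is obtained from it by extension of scalars.
\end{enumerate}
These isomorphisms may multiply $e'$ and all the $N_i$ by a common unit, which does not affect $\mu$.
\end{lemma}
\begin{proof}
Let $y$ be a geometric point of $E_I^\circ$ of characteristic different from $\ell$. Near $y$ the sheaf $\BB_\ell$ is tamely ramified along $E$. In the horizontal case this is because the generic points of the $E_i$ have characteristic zero. In the vertical case it is because the monodromy group is pro-$\ell$, by (i).

By Abhyankar's lemma \cite[XIII, 5.3]{sga}, the restriction of $\BB_\ell$ to the complement of $E$ in the strict henselization at $y$ is a representation of
\[ \prod_{\ell'\neq\mathrm{char}(y)}\zz_{\ell'}(1)^I . \]
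This is the Galois group of the tower obtained by extracting roots of the $z_i$. That description is compatible with generization of $y$, both within $E_I^\circ$ and into $E_J^\circ$. By (iii), all these representations are thus determined by the one at the generic point of $E_I$.

If $\ell$ is auxiliary, take $y$ above a closed point. Conjugation by Frobenius shows that the eigenvalues of local monodromy are roots of unity, and by (i) they equal $1$. If $E_I$ is horizontal, take $y$ to be a complex point. Comparison shows that $\BB$ is unipotent there, hence so is $\BB_\ell$ for every $\ell$. Taking logarithms defines the $N_i$ and proves (2) and (3).

For (1), the inertia group of $K$ acts on the roots of $z_i(s)$ through the $\mathrm{ord}_K(z_i(s))$-th power of the tame character.
\end{proof}

We extend scalars by $\iota$ and write $\mu(x)=\mu(N(x))$ for $x\in\CC$, whenever this is defined. By Lemma~\ref{local} and homogeneity, for every prime $p$ we have
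\begin{equation}\label{formula}
\pair{Z_s,Z'_s}_p=\mathrm{Re}\,\mu(x(s))\qquad(s\in S'(\ov\qq_p)),
\end{equation}
one side being defined if and only if the other is. By Lemma~\ref{local}(3) and Corollary~\ref{continuous}, the function $\mu$ is defined, real and continuous on $\CC^{\mathrm{hor}}$. At rational points of $\CC^{\mathrm{hor}}$ its values are rational and independent of $\ell$.

\begin{proposition}\label{isadelic}
Let $\varphi\colon\CC\to\rr$ be continuous, homogeneous of degree one, and equal to $\mu$ on $\CC^{\mathrm{hor}}$. Then the functions
\[ g'_\infty(s)=\pair{Z_s,Z'_s}_\infty,\qquad g'_p(s)=\varphi(x(s))\quad(p<\infty) \]
form an adelic family on $S'$.
\end{proposition}
\begin{proof}
Fix $\eps>0$. By the lattice form of the Stone--Weierstrass theorem, there is a function $\psi=\min_a\lambda_a-\min_b\lambda'_b$ with $|\varphi-\psi|\leq\eps|x|$ on $\CC$. Here the $\lambda_a,\lambda'_b$ are finitely many linear forms with non-negative rational coefficients.

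After clearing denominators, each of the two minima corresponds to an ideal sheaf generated by monomials in the equations of the $E_i$. Blow up both ideals and normalize. This does not change $\YY\setminus E$, and produces a model divisor with Green function $\psi(x(s))$ at every place. It satisfies \eqref{approx} at all primes.

Let $y$ be a complex point of $E_I^\circ$, with $I\neq\emptyset$. Near $y$, the coordinates $x_i(s)$ with $i\notin I$ are bounded, and the others differ from $-\log|z_i(s)|$ by bounded amounts. As $\psi$ is Lipschitz, Proposition~\ref{arch} gives
\[ |g'_\infty(s)-\psi(x(s))|\leq2\eps\,|x(s)| \]
near $y$. So this holds outside a compact subset of $S'(\cc)$. Let $\chi\colon S'(\cc)\to[0,1]$ be a conjugation invariant continuous function with compact support, equal to $1$ on that subset. Replace the archimedean Green function by $\chi g'_\infty+(1-\chi)\psi(x(s))$. Then \eqref{approx} holds at all places, with $2\eps$ in place of $\eps$.
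\end{proof}

It remains to study the vertical cones. Let $y$ be a closed point of $E_J^\circ$ whose residue field has $Q$ elements, with $\ell\nmid Q$. A lift $\Phi$ of the geometric Frobenius at $y$ acts on $B$. It acts by $1$ on $B/W_{-1}$ and by $Q^{-1}$ on $W_{-2}$, and $\Phi N_i\Phi^{-1}=Q^{-1}N_i$ for $i\in J$. Give the generalized eigenspace of $\alpha$ in $B\otimes_\iota\cc$ the degree $2\log|\alpha|/\log Q$. When these degrees are integers we obtain a $J$-grading, the \emph{Frobenius grading}.

\begin{proposition}\label{abelian}
If $f$ is of abelian type, then $\mu$ is defined and continuous on all of $\CC$.
\end{proposition}
\begin{proof}
By Corollary~\ref{continuous} it suffices to show that the system attached to a vertical stratum $E_I$ is a Lefschetz system.

Let $H$ be the first cohomology of the abelian variety in (ii), and fix a polarization. We use the theory of degenerations \cite[Chapter~III]{fc} at a closed point of a stratum $E_J^\circ$. Let $L$ be the character group of the toric part of the fiber there. Then $H$ has a filtration with graded pieces $L\otimes\qq_\ell$, the first cohomology of the abelian part, and $L^\vee\otimes\qq_\ell(-1)$. They have Frobenius weights $0$, $1$ and $2$. Each $N_i$ with $i\in J$ factors through a map from the last piece to the first. This map is given by a positive semidefinite rational quadratic form $b_i$, and $\sum_{i\in J}b_i$ is positive definite.

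So for $x\in\rr_{>0}^J$ the monodromy filtration of $N(x)$ on $H\otimes_\iota\cc$, centered at $1$, is the filtration by Frobenius weights. This property passes to tensor products, twists and direct summands. Hence the Frobenius grading is a $J$-grading of $B$, and its filtration $M^J$ induces on $V$ the monodromy filtration of $N(x)$ centered at $-1$. By Lemma~\ref{local}(2) we obtain such a grading on the system attached to $I$, for every non-empty $J\subset I$.

The linking condition is now a statement about the monodromy filtrations on $V$ alone. Take $J=I$ in the description above. The system $(H\otimes_\iota\cc,(N_i)_{i\in I})$ is isomorphic to the local monodromy of the polarized variation of weight one whose period matrix has diagonal blocks $\sum z_ib_i$ and $\sqrt{-1}\cdot\mathrm{Id}$. By \cite{ck} the linking condition holds for all tensor powers of this variation. It therefore holds for the direct summand $V$.
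\end{proof}

Without positivity we cannot treat a whole vertical cone. But points over a fixed local field go to infinity only along horizontal faces, and there (WM) suffices.

\begin{proposition}\label{wm}
Let $K$ be a finite extension of $\qq_p$, and let $\varphi$ be as in Proposition~\ref{isadelic}.
\begin{enumerate}
\item On a compact subset of $S'(K)$, the pairing $\pair{Z_s,Z'_s}_p$ takes finitely many values at the points where it is defined.
\item Assume \textup{(WM)}. Then the pairing is defined on $S'(K)$, and for every $\eps>0$ there is a constant $C$ with
\[ |\pair{Z_s,Z'_s}_p-\varphi(x(s))|\leq\eps\,|x(s)|+C\qquad(s\in S'(K)). \]
\end{enumerate}
\end{proposition}
\begin{proof}
Part (1) follows from \eqref{formula}, since $x(s)$ is locally constant. Assume (WM). For each $s$, the monodromy logarithm of $\BB_{\ell,s}$ is Lefschetz for a Frobenius grading. So the pairing is defined, by (L1).

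Suppose that the estimate fails for some $\eps$. As $\YY(K)$ is compact, it fails along a sequence $s$ converging to a point $s_\infty\in E_J^\circ(K)$, and $J\neq\emptyset$ by (1). Let $s_\infty$ reduce into $E_I^\circ$. We have $I\neq J$, because otherwise $x(s)\in\CC^{\mathrm{hor}}$. Along the sequence, $x_i(s)\to\infty$ for $i\in J$, while $x_i(s)$ is eventually a constant $\theta_i>0$ for $i\in I\setminus J$. So we may assume that $x(s)$ is ordered, with
\[ I_{m-1}=J,\qquad I_m=I,\qquad t_m=1,\qquad \theta_m=(\theta_i)_{i\in I\setminus J}. \]

We check the hypotheses of Lemma~\ref{rescale}. As $E_J$ is horizontal, Hodge theory provides the gradings for $j<m$, condition (b), and condition (a) for $j<m$. For $j=m$ we take the Frobenius grading at the reduction of $s_\infty$. We must show that it induces on $\Gr^{M^J}_wV$ the monodromy filtration of $N(\theta_m)$ centered at $w$.

Choose a $K$-analytic arc through $s_\infty$ on which the $z_i$ with $i\in J$ all equal the parameter. After rescaling the parameter it defines a morphism $\mathrm{Spec}\,\mathcal O_K[[t]]\to\YY$. We may assume that $z_i$ pulls back to $ct$ for $i\in J$, with $c\neq0$, and to a unit times $z_i(s_\infty)$ for $i\in I\setminus J$. Then $V$ is the cohomology of a smooth projective variety over $K((t))$. The logarithm of its geometric monodromy is $\sum_{i\in J}N_i$, whose monodromy filtration is $M^J$. So $\mathrm{Gal}(\ov K/K)$ acts on $\Gr_w^{M^J}V$. Since the $N_i$ with $i\in J$ vanish on this space, the logarithm of inertia is a multiple of $N(\theta_m)$. Thus we must show that this Galois representation has the weight--monodromy property in weight $w$.

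After a finite extension, the variety over $K((t))$ has a projective strictly semistable model. In residue characteristic zero the weight spectral sequence degenerates at $E_2$ and abuts to the monodromy filtration; see \cite{it}. Hence, for an open subgroup of $\mathrm{Gal}(\ov K/K)$, the representation $\Gr_w^{M^J}V$ is the cohomology of a complex whose terms are sums of groups $H^a(T)(b)$. Here $a-2b=w$, and $T$ is smooth and projective over a $p$-adic field.

By (WM), the monodromy and the Frobenius grading shifted by $w$ extend to an action of $\mathfrak{sl}_2$ on each term. The differentials commute with both operators, hence with $\mathfrak{sl}_2$. So $\mathfrak{sl}_2$ acts on the cohomology, which proves the required property.

Lemma~\ref{rescale} now gives $\mu(x(s))/t_1\to\mu(\theta_1)$. By continuity $\varphi(x(s))/t_1\to\varphi(\theta_1)=\mu(\theta_1)$. This contradicts the choice of the sequence.
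\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $f$ is of abelian type, put $\varphi=\mathrm{Re}\,\mu$; this is continuous by Proposition~\ref{abelian}. Otherwise let $\varphi$ be any continuous homogeneous extension of $\mu$ from $\CC^{\mathrm{hor}}$ to $\CC$. Let $g_p$ be the average of $g'_p$ over the fibers of $\pi$. By Proposition~\ref{isadelic} and Lemma~\ref{norm}, these are the Green functions of an adelic divisor $\ov D$ on a dense open subset $U\subset S$.

The local pairings are constant on the fibers of $\pi$. So (1) and (2) follow from \eqref{formula} and the remarks after it.

For (3), only the primes in $\Sigma$ contribute to the difference. The points above $s$ have degree at most $\delta\deg\pi$, and $\qq_p$ has finitely many extensions of bounded degree. We sum the estimates of Proposition~\ref{wm}(2) over $\Sigma$. As all the functions $g_{E,p}$ are non-negative, the sum is at most $\eps$ times the average of $h_{\ov E}$ over $\pi^{-1}(s)$, plus a constant. That average is the height of a model divisor on $U$, so it is $O(h(s))$ after shrinking $U$.
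\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Positivity and the Northcott property}

As in \cite{gz1}, the height inequality comes from a lower bound for a volume. We use the following theorem of S.~Boucksom \cite{bo}. Let $L$ be a $\qq$-divisor on a complex projective manifold of dimension $n$, and let $T$ be a closed positive current in $c_1(L)$. Then $\vol(L)\geq\int T_{\mathrm{ac}}^n$, where $T_{\mathrm{ac}}$ is the absolutely continuous part of $T$.

\begin{proof}[Proof of Theorem~\ref{positivity}]
Let $n=\dim S$. Apply Theorem~\ref{main} to $Z$ and $(-1)^q\eta^{d+1-2q}Z$. By Theorem~\ref{hain}, the function $g_\infty$ is plurisubharmonic with Levi form $\beta_Z$. Let $\ov E$ and $\ov D_\eps$ be as in Definition~\ref{def:adelic}, with $\eps\leq1$ rational. From now on we work on generic fibers.

On the compactification carrying $E$, fix a very ample divisor $A$ such that $A-E$ is ample. Pull all divisors back to a smooth compactification $Y_\eps$ of $U$ carrying $D_\eps$, and put $L=D_\eps+\eps E$. By \eqref{approx} there is an integer $C_0$, independent of $\eps$, with $L\leq C_0E$.

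Again by \eqref{approx}, $g_\infty$ is bounded above by a Green function of $L$. So if $z$ is a local equation of $L$, the function $g_\infty+\log|z|$ is plurisubharmonic on $U(\cc)$ and locally bounded above on $Y_\eps(\cc)$. It extends across the boundary and defines a closed positive current in $c_1(L)$ that equals $\beta_Z$ on $U(\cc)$. Therefore
\[ \vol(L)\geq\int_{U(\cc)}\beta_Z^n>0 . \]

Let $H$ be a general member of $|A|$ on $Y_\eps$. For sufficiently divisible $a$ and all $j\geq0$, restriction to $H$ gives
\[ h^0(aL-jA)-h^0(aL-(j+1)A)\leq h^0(H,aC_0A|_H). \]
Summing over $j<4\eps a$ and letting $a\to\infty$, we find
\[ \vol(L-4\eps A)\geq\int_{U(\cc)}\beta_Z^n-4\eps\, nC_0^{n-1}A^n . \]
Fix $\eps$ so small that the right side is positive. Then $L-4\eps A$ is big, so $h_L\geq4\eps h_A-O(1)$ on a dense open subset. There \eqref{approx} gives
\[ h_{\ov D}\geq h_L-2\eps h_E-O(1)\geq2\eps h_A-O(1). \]
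The heights $h_A$ and $h$ are comparable on a dense open subset. The theorem now follows from parts (2) and (3) of Theorem~\ref{main}.
\end{proof}

\begin{remark}
Gao and Zhang \cite{gz2} prove that the Betti stratum of the normal function is Zariski closed. It contains every subvariety $T$ of positive dimension with $\beta_Z^{\dim T}|_T=0$. If $f$ is an abelian scheme, Theorem~\ref{positivity} applies to every other subvariety. By noetherian induction, the inequality then holds on the whole complement of the Betti stratum.
\end{remark}

\subsection{The theorems of Tate and Silverman}

On a punctured disk the error in Proposition~\ref{arch} is bounded, by a theorem of D.~Lear and Pearlstein \cite[Theorem~5.19]{pe}. So if $S$ is a curve and $Z$ is primitive, \cite[Corollary~2.13]{bhj} applies and gives
\begin{equation}\label{degree}
(-1)^q\deg D(Z,\eta^{d+1-2q}Z)=\int_{S(\cc)}\beta_Z .
\end{equation}

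\begin{proof}[Proof of Theorem~\ref{curves}]
Here $\YY$ is an arithmetic surface and $\CC^{\mathrm{hor}}$ is a union of rays. Put $\lambda(x)=\sum\mu(N_i)x_i$, summed over the horizontal $E_i$. The functions $\lambda(x(s))$ are local Weil heights for the pullback of $D(Z,Z')$. At $\infty$ they differ from the local pairing by a bounded amount. At primes outside $\Sigma$ they equal it.

Let $p\in\Sigma$. If $s$ reduces into a vertical stratum $E_I$, then $p$ lies in the ideal of $E_I$, so $\min_{i\in I}x_i(s)\leq\log p$. As $|I|\leq2$, it follows that $x(s)$ stays at bounded distance from $\CC^{\mathrm{hor}}$.

Suppose that $f$ is of abelian type. On the segment $|x|=1$ of a two-dimensional cone, $\mu$ is a rational function by (L1). It is continuous up to the end points by Proposition~\ref{abelian}. So $\mu$ is Lipschitz on each cone, and $\mu(x(s))-\lambda(x(s))$ is bounded.

Under (WM), fix a local field $K$. Near a $K$-point of a horizontal $E_i$ only the coordinate $x_i$ varies. By the proof of Proposition~\ref{wm} and (L1), $\mu-\lambda$ is there a rational function of $x_i$ that is $o(x_i)$. So it is bounded, and by compactness it is bounded on $S'(K)$. This proves (1) in both cases.

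For (2), normalize $h$ to have degree one, and apply (1) to all pairs of elements of a basis of $\Lambda$. As $h(s)\to\infty$, the quadratic forms $Z\mapsto\hat h(Z_s)/h(s)$ converge to the form \eqref{degree}. By Theorem~\ref{hain} this form is positive on $\Lambda\setminus\{0\}$. As it takes rational values, it is positive definite on $\Lambda\otimes\rr$. The same is then true of $\hat h$ once $h(s)$ is large.
\end{proof}

\subsection{Families over projective space}

We use T.~Ekedahl's sieve \cite{ek}. Let $T\subset\mathbb{P}^n_\zz$ be closed of codimension at least two. Then the upper density of the rational points that reduce into $T$ modulo some prime $p>P$ tends to zero as $P\to\infty$.

\begin{proof}[Proof of Theorem~\ref{density}]
Take $\ov D$ from Theorem~\ref{main}, and take $\ov D_\eps$ on a compactification with a birational morphism $\rho$ to $\mathbb{P}^n$. The archimedean case of \eqref{approx} shows that $c_\eps=\deg\rho_*D_\eps$ equals $c+O(\eps)$. The divisor $R=D_\eps-\rho^*\rho_*D_\eps$ lies over a closed subset $T$ of codimension at least two. For large $p$, its local height vanishes at all points that do not reduce into $T$.

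Rational points are equidistributed in any finite product of the spaces $\mathbb{P}^n(\qq_p)$ with $p\leq\infty$. Together with the sieve, this shows that the following holds outside a set of arbitrarily small upper density. The height $h_R(s)$ is bounded, and for each $p\in\Sigma$ the point $s$ lies in a fixed compact subset of $U(\qq_p)$.

For such $s$, the terms with $p\in\Sigma$ in $h_{\ov D}(s)$ are bounded. By Proposition~\ref{wm}(1), so are those in $\pair{Z_s,Z'_s}$ when it is defined. Hence
\[ \pair{Z_s,Z'_s}=h_{\ov D}(s)+O(1)=c\,h(s)+O(\eps\, h(s))+O(1), \]
where the constant in $O(\eps\,h(s))$ does not depend on $\eps$. This proves the first assertion. The second follows from Theorem~\ref{hain} and \eqref{degree}, applied to a general line.
\end{proof}

We end with P.~Griffiths's example of lines on a quintic threefold.

\begin{corollary}
Let $L_1,L_2\subset\mathbb{P}^4_\qq$ be skew lines. Let $S$ be the space of smooth quintics containing both, and let $h(s)$ be the height of the equation of $X_s$. For every $\eps>0$, the inequality
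\[ \bigl|\pair{L_1-L_2,L_1-L_2}_{X_s}-14\,h(s)\bigr|\leq\eps\,h(s) \]
holds for a set of $s\in S(\qq)$ of density one.
\end{corollary}
\begin{proof}
The pairing is defined for every $s$, since P.~Scholze \cite{sz} proved the weight--monodromy conjecture for smooth hypersurfaces. So we only need to compute $c$, which we do on a general pencil $\mathcal X\subset\mathbb{P}^4\times\mathbb{P}^1$.

Along $P_i=L_i\times\mathbb{P}^1$, the three normal derivatives of the equation are general sections of $\mathcal O(4,1)$, so they have no common zero. Thus every fiber is smooth along both lines. The linear system embeds the complement of the lines. So $\mathcal X$ is smooth and each singular fiber has a single node. Every fiber therefore has $H^4=\qq$, and $P_1-P_2$ is homologically trivial on all fibers. The local indices are then intersection multiplicities, and $c=(P_1-P_2)^2=2P_1^2$.

The normal bundle of $P_1$ in $\mathcal X$ is the kernel of a surjection $\mathcal O(1,0)^{3}\to\mathcal O(5,1)$. Its second Chern number is $10-3=7$. Hence $c=14$.
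\end{proof}

\end{document}
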